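# Smooth solutions of the defocusing half-wave equation on the circle with unbounded Sobolev norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** At every positive mass we construct a $C^\infty$ solution of $i\partial_tu=|D|u+|u|^2u$ on the circle such that $\|u(t)\|_{H^s}\sim C_s(t^2\log t)^{s-1/2}$ for all $s>1/2$. Unbounded orbits were previously known only in $H^s$ with $s<3/2$. The growth is driven by the second-order correction to the resonant Szegő dynamics.

## 1. Introduction

Consider
$$i\partial_tu=|D|u+|u|^2u,\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z,\quad D=-i\partial_x.\tag{HW}$$
All spatial integrals use the normalized measure. We use one external result [GG1, Proposition 1]: for $s\ge1/2$, each datum in $H^s(\mathbb T)$ generates a unique solution in $C(\mathbb R,H^s)$. Mass and energy bound the $H^{1/2}$ norm.

**Previous results.** Gérard and Grellier [GG1] and Pocovnicu [P] approximated small solutions by solutions of the cubic Szegő equation, and deduced norm growth on finite time intervals. Generic *smooth* Szegő solutions are unbounded in every $H^s$, $s>1/2$ [GG2], and Gérard and Grellier asked whether (HW) has unbounded trajectories [GG2, Remark 1]. Thirouin [T] proved the upper bound $e^{Ct^2}$.

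On the line, transient growth was obtained in [GLPR] for the focusing equation. Chen [C2] proved generic unboundedness on the line by placing packets arbitrarily far apart, which is not possible on the circle.

On the circle, the best result is also due to Chen [C1]. At every mass he constructs solutions in $\bigcap_{r<3/2}H^r$ whose $H^s$ norms grow exponentially for $1/2<s<3/2$. He also proves that, for an open dense set of parameters of full measure, these solutions never belong to $H^{3/2}$. To my knowledge, it has remained open whether a smooth solution of (HW), or any $H^s$ solution with $s\ge3/2$, can have an unbounded orbit. We settle this problem.

**Theorem.** *Let $M>0$. Fix an integer $\ell\ge M$, and put $A=\sqrt{M/(2\ell)}$ and $\sigma=1+A$. There is a solution $u\in C^\infty(\mathbb R\times\mathbb T)$ of (HW) with $\|u(t)\|_{L^2}^2=M$ such that, for every $s>1/2$,*
$$\|u(t)\|_{H^s}=C_s\,(t^2\log t)^{s-\frac12}\,(1+o(1))\qquad(t\to+\infty),$$
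*where*
$$C_s=\sigma\,(2\ell)^{3s-\frac12}(A\sigma)^{s-\frac12}\,\Gamma(2s+1)^{\frac12}.$$
*The solution is bounded on $[0,\infty)\times\mathbb T$, and its $L^2$ distance to the set $\{\sqrt M e^{i\theta-i\ell x}:\theta\in\mathbb R\}$ tends to zero.*

The rate is slower than in [C1]. We make no claim about exponential growth or genericity for smooth data.

**The idea.** Pocovnicu [P] splits the nonlinearity into its resonant Szegő part and an oscillatory part. Removing the latter produces a corrector proportional to $|D|^{-1}\Pi_-(|u|^2u)$, which feeds back into the averaged equation at second order. We use this idea with a different small parameter: the width $\kappa$ of a soliton of fixed height riding on a plane wave.

As in [C1], the first-order model is Xu's perturbed Szegő equation [X]. We choose the soliton height exactly at the edge of the range where that model concentrates exponentially. There the first-order mechanism vanishes and the second-order term decides the motion. With $b=-\dot\kappa/\kappa$, the energy is, to leading order,
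$$\frac{\sigma}{4A}\,\kappa b^2-\frac{\sigma^2}{2}\,\kappa^2\log\frac1\kappa .$$
The second term comes from the corrector. Zero energy gives $\kappa\sim(A\sigma t^2\log t)^{-1}$. Because $b\to0$, the averaging can be continued to all orders, and this is what yields smoothness.

The change of variables in §2.1, the rational profile, and a splitting like that of §3 appear in [C1]. Elimination of the carrier mode is as in [FGL]. Integrating backwards from an accurate approximate solution follows [Me, KMR, GLPR]. Determining $b$ from the energy is inspired by minimal-mass blow-up [RS, LMR].

## 2. Reduction and notation

Set $\nu=1-A^2=2\sigma-\sigma^2$. Since $A^2\le1/2$, we have $\nu\ge1/2$. Constants may depend on $A$.

Operators are real-linear, and $\langle f,g\rangle=\operatorname{Re}\int f\bar g$. Let $\Pi_\pm$ project onto strictly positive and strictly negative frequencies. Write $f_\pm=\Pi_\pm f$ and $\Pi=\Pi_++\Pi_-$.

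### 2.1. Removing the carrier

The substitution
$$u(t,x)=\sqrt{2\ell}\,e^{-i\ell(x+t)}\,v\big(2\ell t,\,2\ell(x-t)\big)\tag{1}$$
turns (HW) into
$$iv_t=\Lambda v+|v|^2v,\tag{2}$$
where $\Lambda$ has symbol $-1$ for $k\ge1$ and $2|k|$ for $k\le0$. We call the variables of $v$ $(t,y)$.

For $w$ of mean zero with $m=\|w\|_{L^2}^2<A^2$, put $a=\sqrt{A^2-m}$ and
$$N(w)=\tfrac12\int(|a+w|^2-A^2)^2,\qquad H(w)=\langle\Lambda w,w\rangle+N(w),\qquad P(w)=\langle Dw,w\rangle.$$
Then $dN(w)h=2\langle n(w),h\rangle$, where
$$n(w)=\Pi\mathsf C-\gamma w,\qquad \mathsf C=|a+w|^2(a+w),\qquad\gamma=\langle\mathsf C,1\rangle/a.\tag{3}$$
Suppose that $w$ is an $H^1$ solution of
$$iw_t=\Lambda w+n(w)\tag{4}$$
and that $\dot\vartheta=\gamma$. Then $v=e^{-i\vartheta}(a+w)$ solves (2) and has mass $A^2$. For the nonzero modes this is (4). The zero mode requires $\gamma a+i\dot a=\int\mathsf C$. The real part is the definition of $\gamma$, and the imaginary part follows from $a\dot a=\langle w,i\mathsf C\rangle=-\langle a,i\mathsf C\rangle$.

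Write $N=N_0+N_1$, and correspondingly $n=n_0+n_1$, where
$$N_0=\tfrac12\int(|A+w|^2-A^2)^2,\qquad n_0=\Pi\big[(|A+w|^2-A^2)(A+w)\big],$$
$$N_1=-2m\int(\operatorname{Re}w)^2+2(a-A)\int|w|^2\operatorname{Re}w-\tfrac12m^2.\tag{5}$$

### 2.2. Norms at scale $\kappa$

For small $\kappa>0$ set
$$\varepsilon=\big(\kappa\log\tfrac1\kappa\big)^{1/2},\qquad\delta=\kappa\partial_\kappa,\qquad(f,g)=\kappa^{-1}\langle f,g\rangle,$$
$$\|f\|_{Z^s}^2=\kappa^{-1}\sum_k(1+\kappa|k|)^{2s}|\hat f(k)|^2 .$$
For mean-zero functions, define $X^s$ and $Y^s$ by inserting in this sum the factors $\omega_k$ and $\omega_k^{-1}$ respectively, where
$$\omega_k=1+\kappa k\quad(k>0),\qquad\omega_k=|k|\quad(k<0).$$
We omit the index when $s=0$. The spaces $X$ and $Y$ are dual under $(\cdot,\cdot)$.

The definitions, with Young's and the Cauchy–Schwarz inequalities, give uniformly in $\kappa$
$$\begin{gathered}\|f\|_{Z^{s+1/2}}\lesssim\|f\|_{X^s},\qquad\|\Pi f\|_{Y^s}\lesssim\|f\|_{Z^{s-1/2}},\\ \|V\|_{L^\infty}\lesssim\|V\|_{Z^1},\qquad\|Vf\|_{Z^s}\lesssim_s\|V\|_{Z^{|s|+1}}\|f\|_{Z^s}.\end{gathered}\tag{6}$$
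Negative frequencies interact weakly with concentrated functions:
$$\|Vh\|_{Z^{1/2}}+\|V\bar h\|_{Z^{1/2}}\lesssim\varepsilon\|V\|_{Z^2}\|h\|_X\qquad\text{if }h=h_-.\tag{7}$$
To see this, split $h$ at $|k|=1/\kappa$. The low part satisfies $\sum|\hat h(k)|\lesssim\varepsilon\|h\|_X$, and Young's inequality applies. The high part has $Z^{1/2}$ norm $O(\kappa^{1/2}\|h\|_X)$, and (6) applies.

### 2.3. Symbols

For $E\in\{X,Y,Z\}$, let $S^j(E)$ be the class of smooth families $f(\kappa)\in C^\infty(\mathbb T)$, defined for small $\kappa>0$, such that
$$\|\delta^lf\|_{E^s}\lesssim_{l,s}\varepsilon^j\qquad\text{for all }l,s\ge0.$$
Let $S^j$ be the analogous class of scalars, and let $S^\infty=\bigcap_jS^j$. For mean-zero functions, $S^\infty(E)$ does not depend on $E$. We use the following elementary facts.

* The operator $\delta$ preserves order, and $\kappa\in S^2$. Orders add under products in $Z$, under the pairing $(\cdot,\cdot)$, and under multiplication by scalar symbols.
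* If $f\in S^2$ and $f\gtrsim\varepsilon^2$, then $f^{\pm1/2}\in S^{\pm1}$.
* (Borel summation.) Given $f_j\in S^j(E)$, $j\ge j_0$, there is $f$ with $f-\sum_{j<J}f_j\in S^J(E)$ for all $J$. One multiplies $f_j$ by a fixed cutoff in $\kappa/\kappa_j$, with $\kappa_j\to0$ fast enough, and sums. The same holds for scalars.

If $w\in S^0(Z)$ has mean zero, then $m$, $a-A$ and the two integrals in (5) lie in $\kappa S^0$. Hence $N_1(w)\in\kappa^2S^0$ and $n_1(w)\in\kappa S^0(Z)$. Moreover, $n_1'(w)$ is $\kappa$ times a finite sum of operators
$$h\mapsto\Pi(Uh),\qquad h\mapsto\Pi(U\bar h),\qquad h\mapsto(U_1,h)U_2,\tag{8}$$
with $U\in S^0+S^0(Z)$ and $U_1,U_2\in S^0(Z)$.

## 3. The soliton and its Hessian

Let $z=e^{iy}$ and $p=\sqrt{1-\kappa}$, and define
$$\Theta=\frac{p-z}{1-pz},\qquad e_0=p-\Theta=\frac{\kappa z}{1-pz},\qquad e_j=\Theta^je_0 .$$
We have $|\Theta|=1$ and $\int\Theta^j=p^{|j|}$. The function $\kappa^{-1}|e_0|^2$ is the Poisson kernel at $p$. Hence the $e_j$, $j\in\mathbb Z$, are orthonormal for $\kappa^{-1}\int f\bar g$. By the change of variable $z\mapsto\Theta$, those with $j\ge0$ form a basis of $\Pi_+L^2$.

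Direct computation gives
$$|e_0|^2=\kappa+p(e_0+\bar e_0),\qquad\delta e_0=e_0-\frac{e_0^2}{2p}=\frac{pe_0+e_1}{2p},\tag{9}$$
$$\kappa De_j=\big(1-p\Theta+j|1-p\Theta|^2\big)e_j.\tag{10}$$
In particular, for $h=\sum_{j\ge0}\alpha_je_j$,
$$(\kappa Dh,h)=\sum_{j\ge0}(j+1)|\alpha_j-p\alpha_{j+1}|^2.\tag{11}$$
For $k\ge1$ we have $\hat e_0(k)=\kappa p^{k-1}$ and $|\delta^l\hat e_0(k)|\lesssim_l\kappa e^{-\kappa k/4}$. With (9), this shows that
$$e_0,e_1\in S^0(X),\qquad\bar e_0,\bar e_1\in S^1(Y).\tag{12}$$

Define
$$q=-\sigma e_0,\quad Q=A+q,\quad c=\sigma\kappa,\quad\phi=\frac{e_0+e_1}{\sqrt2},\quad\psi=\frac{e_0-e_1}{\sqrt2}.$$
By (9) and (10), modulo $\kappa S^0(X)$,
$$\delta q\equiv-\frac{\sigma}{\sqrt2}\,\phi,\qquad\kappa Dq\equiv-\sqrt2\,\sigma\psi.\tag{13}$$
In a frame moving with speed $c$, the right side of (4) becomes
$$\mathcal G(w)=(\Lambda-cD)w+n(w).$$

**Lemma 1.** *We have $P(q)=\sigma^2$ and $H(q)\in\kappa^2S^0$. The function $g:=\mathcal G(q)$ equals $\bar q$ modulo $\kappa S^0(Z)$. In particular, $g\in S^1(Y)$.*

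*Proof.* The first claim follows from (11). By (9),
$$|Q|^2-A^2=\sigma(\sigma p-A)(e_0+\bar e_0)+\sigma^2\kappa,\qquad\sigma p-A\in1+\kappa S^0.$$
Hence $N_0(q)=\sigma^2\kappa(\sigma p-A)^2+\sigma^4\kappa^2/2$, while $\langle\Lambda q,q\rangle=-\sigma^2\kappa$. This gives the second claim. Finally, $\kappa De_0=\kappa e_0+pe_0^2$, so modulo $\kappa S^0(Z)$,
$$n(q)\equiv-\sigma(e_0+\bar e_0)-\sigma^2e_0^2,\qquad(\Lambda-cD)q\equiv\sigma e_0+\sigma^2e_0^2.\qquad\square$$

Consider the symmetric operator $\mathcal L=\Lambda-cD+n_0'(q)$. Explicitly, $\mathcal L=\mathcal L^0+\mathcal V$ with
$$\mathcal L^0h=(\Lambda-cD+A^2)h+A^2\bar h,\qquad\mathcal Vh=\Pi\big[2(|Q|^2-A^2)h+(Q^2-A^2)\bar h\big].$$
The coefficients of $\mathcal V$ lie in $S^0(Z)$. By (7) and (12),
$$|(\mathcal Lh_-,f)|\lesssim\varepsilon\|h_-\|_X\|f\|_Z\qquad\text{for }f\in\operatorname{span}_{\mathbb C}(e_0,e_1).\tag{14}$$

**Lemma 2.** *Let $h=\sum_{j\ge0}\alpha_je_j=h_T+h_\sharp$, where*
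$$h_T=\alpha_0e_0+\alpha_1e_1=\beta_1\phi+\beta_2\,i\phi+\beta_3\psi+\beta_4\,i\psi,\qquad\beta_j\in\mathbb R.$$
*Then $(\mathcal Lh,h)=B(h_T)-\mathcal S(h_\sharp)+O(\kappa\|h\|_Z^2)$, where*
$$B(h_T)=2A\sigma\beta_2^2+4\sigma\beta_1\beta_3+2\sigma(\sigma+1)\beta_3^2,$$
$$\mathcal S(h_\sharp)=\nu\sum_{j\ge2}|\alpha_j|^2+\sigma\sum_{j\ge2}(j-1)|\alpha_j-p\alpha_{j+1}|^2\asymp\|h_\sharp\|_X^2.$$

*Proof.* We have
$$(\mathcal Lh,h)=-\sigma(\kappa Dh,h)+\big((2|Q|^2-A^2-1)h,h\big)+\kappa^{-1}\operatorname{Re}\int\bar Q^2h^2.$$
Up to $O(\kappa)$ in $L^\infty$,
$$Q=\sigma\Theta-1,\qquad2|Q|^2-A^2-1=-\nu+2\sigma|1-p\bar\Theta|^2.$$
By orthonormality,
$$\|(1-p\bar\Theta)h\|_Z^2=p^2|\alpha_0|^2+\sum_{j\ge0}|\alpha_j-p\alpha_{j+1}|^2.$$
Since $e_0=p-\Theta$, the number $\kappa^{-1}\int\Theta^je_0^2$ equals $0$ for $j\ge0$, $-p$ for $j=-1$, and $\kappa$ for $j=-2$. Thus the last term of $(\mathcal Lh,h)$ is
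$$\operatorname{Re}(2\sigma\alpha_0^2-2\sigma^2\alpha_0\alpha_1)+O(\kappa\|h\|_Z^2).$$
Now add the three terms, using (11). The coefficient of $|\alpha_j-p\alpha_{j+1}|^2$ is $\sigma(1-j)$, which vanishes at $j=1$. Up to the stated error, we obtain $-\mathcal S(h_\sharp)$ plus
$$\sigma|\alpha_0-\alpha_1|^2+\sigma^2|\alpha_0|^2-\nu|\alpha_1|^2+\operatorname{Re}(2\sigma\alpha_0^2-2\sigma^2\alpha_0\alpha_1).$$
In the coordinates $\beta_j$ this is $B$. The norm equivalence follows from (11). $\square$

**Lemma 3.** *For small $\kappa$ and $F\in Y$, there is a unique pair $(h,\eta)\in X\times\mathbb R$ with*
$$\mathcal Lh+\eta\,i\psi=F,\qquad(h,i\psi)=0.$$
*It satisfies $\|h\|_X+|\eta|\lesssim\|F\|_Y$. Write $h=\mathcal KF$. If $F\in S^j(Y)$, then $\mathcal KF\in S^j(X)$ and $\eta\in S^j$.*

*Proof.* Let $h=h_T+h_\sharp+h_-$ be orthogonal to $i\psi$. The matrix $J$ of $B$ on $\{\beta_4=0\}$ is invertible and independent of $\kappa$. Test against $h'=Jh_T-h_\sharp+h_-$.

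The cross terms between $h_\sharp$ and $h_-$ cancel by symmetry. By (7), $(\mathcal Lh_-,h_-)\ge\|h_-\|_X^2$ for small $\kappa$. The polarized form of Lemma 2 and (14) therefore give
$$(\mathcal Lh,h')\ge\|Jh_T\|_Z^2+\mathcal S(h_\sharp)+\|h_-\|_X^2-C\varepsilon\|h\|_X^2\gtrsim\|h\|_X^2 .$$
Since $\|h'\|_X\lesssim\|h\|_X$, the bounded symmetric form of $\mathcal L$ is uniformly invertible on $\{h\in X:(h,i\psi)=0\}$. Testing the equation against $i\psi$ bounds $\eta$.

The symbol of $\Lambda-cD$ has modulus comparable to $\omega_k$. So (6) gives
$$\|h\|_{X^s}\lesssim\|F\|_{Y^s}+\|h\|_{X^{s-1}}.$$
By induction on the integer $s\ge0$, the map
$$(h,\eta)\mapsto\big(\mathcal Lh+\eta\,i\psi,\ (h,i\psi)\big)$$
is uniformly invertible from $X^s\times\mathbb R$ to $Y^s\times\mathbb R$. It is smooth in $\kappa$, and all its $\delta$-derivatives are uniformly bounded between the same spaces. Differentiating the equation gives the symbol estimates. $\square$

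## 4. Averaging to all orders

**Proposition 4.** *There are $W\in q+S^1(X)$ and a positive $b\in S^1$ such that*
$$b^2=2A\sigma\varepsilon^2(1+o(1)),\qquad P(W)-\sigma^2\in S^\infty,$$
$$R:=\mathcal G(W)+ib\,\delta W\in S^\infty(X).$$

*Proof.* Define
$$G(w)=\kappa^{-1}\big[H(w)-c(P(w)-\sigma^2)\big],$$
so that $dG(w)h=2(\mathcal G(w),h)$. We first solve $R=0$ up to a multiple of $i\psi$, together with $G(W)=0$. We then show that the multiple is negligible.

**Step 1: leading terms.** Put
$$\chi=-\mathcal Kg\in S^1(X),\qquad\zeta=-\mathcal K(i\delta q)\in S^0(X),$$
$$E=-G(q)-(g,\chi)\in S^2,\qquad\mu=(\mathcal L\zeta,\zeta)\in S^0.$$
The averaging corrector $\chi_*=-(2|D|)^{-1}\bar q$ is orthogonal to $i\psi$ and satisfies $\|\chi_*\|_Z\lesssim\kappa^{1/2}$. By Lemma 1, $\|\mathcal L\chi_*+g\|_Y\lesssim\kappa^{1/2}$. Hence $\|\chi-\chi_*\|_X\lesssim\kappa^{1/2}$. Since $G(q)=O(\kappa)$,
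$$E=\frac{\sigma^2\kappa}{2}\sum_{k\ge1}\frac{p^{2k-2}}k+O(\varepsilon\kappa^{1/2})=\frac{\sigma^2}{2}\varepsilon^2(1+o(1)).\tag{15}$$
Lemma 2 and (14) give $\mathcal L(i\phi)=2A\sigma\,i\phi+O_Y(\varepsilon)$. Thus $\mathcal K(i\phi)=i\phi/(2A\sigma)+O_X(\varepsilon)$. By (13),
$$\mu=(i\delta q,\mathcal K(i\delta q))=\frac{\sigma}{4A}+O(\varepsilon).\tag{16}$$

**Step 2: iteration.** Write
$$\mathcal G(q+h)=g+\mathcal Lh+\mathcal N(h),$$
$$G(q+h)=G(q)+2(g,h)+(\mathcal Lh,h)+G_3(h),$$
where $G_3(h)=2\int_0^1(\mathcal N(\theta h),h)\,d\theta$.

The term $\mathcal N(h)$ consists of quadratic and cubic terms in $h$, plus $n_1(q+h)-n_1(q)$. Therefore, if $h,h'\in S^1(X)$ and $h-h'\in S^j(X)$, then
$$\mathcal N(h)-\mathcal N(h')\in S^{j+1}(Y),\qquad G_3(h)-G_3(h')\in S^{j+2}.\tag{17}$$
In particular, $\mathcal N(h)\in S^2(Y)$ and $G_3(h)\in S^3$.

We seek $W=q+h$ with $h=\chi+b\zeta+r$, where $b\in S^1$, $r\in S^2(X)$ and $(r,i\psi)=0$. The equations $\mathcal KR=0$ and $G(W)=0$ become
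$$r=-\mathcal K\big[\mathcal N(h)+ib\,\delta h\big],\tag{18}$$
$$\mu b^2=E+2b(i\delta q,r)-(\mathcal Lr,r)-G_3(h).\tag{19}$$

Start with $r_0=0$ and $b_0=\sqrt{E/\mu}$. Let $r_{j+1}$ be the right side of (18) evaluated at $(r_j,b_j)$. Define $b_{j+1}>0$ by setting $\mu b_{j+1}^2$ equal to the right side of (19) evaluated at $(r_{j+1},b_j)$. That right side lies in $E+S^3$. So, for small $\kappa$, $b_{j+1}$ is well defined, belongs to $S^1$, and is comparable to $\varepsilon$.

Suppose two inputs $(r,b)$ differ by symbols of order $l$. By (17), the new values of $r$ differ by order $l+1$. The right sides of (19) then differ by order $l+2$, so the new values of $b$ differ by order $l+1$. Consequently
$$r_{j+1}-r_j\in S^{j+2}(X),\qquad b_{j+1}-b_j\in S^{j+2}.$$
Borel summation gives $(r,b)$ satisfying (18) and (19) modulo $S^\infty$. The asymptotics of $b$ follow from (15) and (16). By Lemma 3, for some real $\eta\in S^1$,
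$$G(W)\in S^\infty,\qquad R-\eta\,i\psi\in S^\infty(X).$$

**Step 3: the multiplier is negligible.** Translation invariance gives $(\mathcal G(W),i\kappa DW)=0$. Pairing $R$ with $i\kappa DW$ therefore yields
$$\eta\,(\psi,\kappa DW)\equiv\tfrac b2\,\delta[P(W)]\pmod{S^\infty}.\tag{20}$$
By (13), $(\psi,\kappa DW)\to-\sqrt2\sigma\ne0$.

Next, $(\mathcal G(W),\delta W)=(R,\delta W)$ and $\delta c=c$, so
$$\delta[\kappa G(W)]=2\kappa(R,\delta W)-c\,(P(W)-\sigma^2).$$
Thus
$$\sigma\,(P(W)-\sigma^2)\equiv2\eta\,(i\psi,\delta W)\pmod{S^\infty}.\tag{21}$$
If $\eta\in S^j$, then (21) gives $P(W)-\sigma^2\in S^j$, and (20) gives $\eta\in S^{j+1}$. By induction, both lie in $S^\infty$. $\square$

From now on $\kappa=\kappa(t)$ solves $\dot\kappa=-b(\kappa)\kappa$, with a small positive initial value. Separation of variables gives $t\sim2(2A\sigma)^{-1/2}\varepsilon^{-1}$. Hence
$$\varepsilon\asymp t^{-1},\qquad\kappa(t)=\frac{1+o(1)}{A\sigma\,t^2\log t}.\tag{22}$$
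On symbols, $\partial_t=-b\delta$. In particular,
$$iW_t=\mathcal G(W)-R,\qquad\|R(t)\|_{H^s}=O(t^{-\infty})\quad\text{for all }s.\tag{23}$$

## 5. Polynomial bounds for the linearized flow

Let $\mathcal L_t=\mathcal G'(W(t))=\mathcal L^0+\mathcal V_t$. This is a symmetric operator. It is the sum of a real Fourier multiplier and an operator bounded on each $H^s$. Let $\mathcal U(t,\tau)$ be the propagator of $ih_t=\mathcal L_th$ on mean-zero functions.

**Proposition 5.** *There is $T_0$ such that, for each integer $s\ge1$ and some exponent $p_s$,*
$$\|\mathcal U(t,\tau)\|_{H^s\to H^s}\lesssim_s\tau^{p_s}\qquad(T_0\le t\le\tau).$$

*Proof.* By density it suffices to consider a smooth solution $h$. We first prove the bound in $H^{1/2}$. The Hessian is indefinite, so we combine two almost conserved energies.

By (6) and (8), $\mathcal L_t-\mathcal L$ has norm $O(\varepsilon)$ on $Z$ and on $Z^{1/2}$, and
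$$|(\dot{\mathcal L}_tf,f)|\lesssim\varepsilon\|f\|_X^2 .$$
By (7),
$$\|\mathcal V_tf\|_{Z^{1/2}}+\|\mathcal V_t\bar f\|_{Z^{1/2}}\lesssim\varepsilon\|f\|_X\qquad\text{if }f=f_-.\tag{24}$$
Differentiating the factor $\kappa^{-1}$ in $(\cdot,\cdot)$ produces a factor $b=O(\varepsilon)$.

**Step 1: symmetry directions.** Put $u_1=i\kappa DW$ and $u_2=\delta W$. By (13),
$$u_1=-\sqrt2\sigma\,i\psi+O_X(\varepsilon),\qquad u_2=-\frac\sigma{\sqrt2}\phi+O_X(\varepsilon).\tag{25}$$
Let $\mathcal D=\partial_t+i\mathcal L_t$. Apply $\kappa\partial_y$ and $\delta$ to $\mathcal G(W)+ib\,\delta W=R$. Up to $O(t^{-\infty})$ in every norm, we obtain
$$\mathcal Du_1=-bu_1,\qquad\mathcal Du_2=\sigma u_1+(\delta b)u_2.\tag{26}$$
In particular,
$$\mathcal L_tu_1=O_Z(\varepsilon),\qquad\mathcal L_tu_2=-i\sigma u_1+O_Z(\varepsilon).\tag{27}$$
Also, $(iu_1,u_2)=-\frac12\delta[P(W)]=O(t^{-\infty})$.

Decompose
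$$h=a_1u_1+a_2u_2+r,\qquad a_j\in\mathbb R,\quad(r,u_j)=0.$$
Set $\pi_j=(r,iu_j)$ and
$$\mathcal A^2=\|r\|_X^2+\kappa^{-1}\pi_1^2+\kappa^2a_1^2+\kappa a_2^2 .$$
Note that $|\pi_1|\le\kappa^{1/2}\mathcal A\le\varepsilon\mathcal A$. By (26),
$$\mathcal Dr=\gamma_1u_1+\gamma_2u_2+O(t^{-\infty}\mathcal A),\tag{28}$$
where
$$\gamma_1=-\dot a_1+ba_1-\sigma a_2,\qquad\gamma_2=-\dot a_2-(\delta b)a_2 .$$
Differentiating the orthogonality conditions gives
$$(\mathcal Dr,u_j)=(i\mathcal L_tr,u_j)-(r,\partial_tu_j)=O(\|r\|_X).$$
Hence $|\gamma_j|\lesssim\mathcal A$, by (25).

By symmetry of $\mathcal L_t$, we have $\dot\pi_j=b\pi_j+(\mathcal Dr,iu_j)+(r,i\mathcal Du_j)$. Therefore
$$\dot\pi_1=O(t^{-\infty}\mathcal A),\qquad\dot\pi_2=\sigma\pi_1+O(\varepsilon\mathcal A)=O(\varepsilon\mathcal A).$$
It follows that each of
$$\kappa^{-1}\pi_1^2,\qquad\pi_2^2,\qquad\kappa^2a_1^2,\qquad\kappa a_2^2\tag{29}$$
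has time derivative $O(\varepsilon\mathcal A^2)$.

**Step 2: two energies.** Let $\mathcal E=(\mathcal L_tr,r)$. By (27) and (28),
$$\dot{\mathcal E}=2\sum_j\gamma_j(r,\mathcal L_tu_j)+O(\varepsilon\mathcal A^2)=O(\varepsilon\mathcal A^2).\tag{30}$$

Next let $\mathcal E_+=(\mathcal L_tr_+,r_+)$ and $\Phi=\Pi_+\mathcal L_tr_+$. Then $\|\Phi\|_{Z^{-1/2}}\lesssim\|r\|_X$. By (24) and (28),
$$\partial_tr_+=-i\Phi-iA^2\overline{r_-}+\sum_j\gamma_j\Pi_+u_j+O_{Z^{1/2}}(\varepsilon\mathcal A).$$
Pair this equation with $2\Phi$. The first term contributes zero. The $\gamma_j$ terms contribute $O(\varepsilon\mathcal A^2)$, by (27), the bound on $\pi_1$, and $\|\Pi_-u_j\|_X\lesssim\varepsilon$. For the second term, symmetry and (24) give
$$(\Phi,-i\overline{r_-})=\big(r_+,(\nu+cD)\,i\overline{r_-}\big)+O(\varepsilon\|r\|_X^2).$$
The part containing $cD$ is $O(\kappa^{1/2}\|r\|_X^2)$. Writing $r_k=\hat r(k)$, we obtain
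$$\dot{\mathcal E}_+=\frac{2\nu A^2}{\kappa}\sum_{k\ge1}\operatorname{Im}(r_kr_{-k})+O(\varepsilon\mathcal A^2).\tag{31}$$

To cancel this sum, put $\Omega_k=2|k|+2A^2-1$ for $k\ne0$, and
$$\mathcal C=\frac{2\nu A^2}{\kappa}\sum_{k\ge1}\frac{\operatorname{Re}(r_kr_{-k})}{\Omega_k}.$$
Under the flow $ir_t=\mathcal L^0r$ one has, for $k\ge1$,
$$i\dot r_k=-(\nu+ck)r_k+A^2\overline{r_{-k}},\qquad i\dot r_{-k}=((2+c)k+A^2)r_{-k}+A^2\overline{r_k}.$$
So $\frac d{dt}\operatorname{Re}(r_kr_{-k})=\Omega_k\operatorname{Im}(r_kr_{-k})$ for that flow. Up to $O(\varepsilon\mathcal A^2)$, the other terms in (28) contribute to $\dot{\mathcal C}$ the quantity
$$2\nu A^2\Big(-i\mathcal V_tr+\sum_j\gamma_ju_j,\ \rho\Big),\qquad\rho=\Omega(D)^{-1}\bar r .$$
Both $\rho_-$ and $\overline{\rho_+}$ have $X$ norm $O(\|r\|_Z)$. By symmetry of $\mathcal V_t$, (24), (12) and (25), this contribution is also $O(\varepsilon\mathcal A^2)$. With (31), we conclude that
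$$\frac d{dt}(\mathcal E_+-\mathcal C)=O(\varepsilon\mathcal A^2).\tag{32}$$

**Step 3: coercivity.** Let $\mathcal H=\mathcal E-2(\mathcal E_+-\mathcal C)$. By (24),
$$\mathcal H=-\mathcal E_++\frac1\kappa\sum_{k\ge1}\Big[((2+c)k+A^2)|r_{-k}|^2+2\theta_k\operatorname{Re}(r_kr_{-k})\Big]+O(\varepsilon\|r\|_X^2),$$
where
$$0<\theta_k=A^2\Big(1+\frac{2\nu}{\Omega_k}\Big)\le\frac{3A^2}{1+2A^2}\le\frac34 .$$
Write $r_+=\sum\alpha_je_j$. By (25) and the orthogonality conditions,
$$|\alpha_0|+|\alpha_1|\lesssim|\pi_1|+|\pi_2|+\varepsilon\|r\|_X.$$
Lemma 2 and $\nu\ge1/2$ then give
$$-\mathcal E_+\ge\tfrac12\|r_+\|_Z^2+\sigma\sum_{j\ge2}(j-1)|\alpha_j-p\alpha_{j+1}|^2-C\big(\pi_1^2+\pi_2^2+\varepsilon\|r\|_X^2\big).$$
For $k\ge1$,
$$\tfrac12|r_k|^2+2k|r_{-k}|^2-\tfrac32|r_k||r_{-k}|\ge\tfrac1{10}\big(|r_k|^2+k|r_{-k}|^2\big).$$
Together with (11), these bounds show that, for large $t$,
$$\mathcal H\ge c_1\|r\|_X^2-C_1(\pi_1^2+\pi_2^2),\qquad c_1>0.$$
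Hence, for $t\ge T_0$,
$$\mathcal I:=\mathcal H+C_1\pi_2^2+\kappa^{-1}\pi_1^2+\kappa^2a_1^2+\kappa a_2^2\asymp\mathcal A^2.$$
By (22), (29), (30) and (32), $|\dot{\mathcal I}|\le C\mathcal I/t$. Moreover, $\mathcal A$ is equivalent to $\|h\|_{H^{1/2}}$ up to fixed powers of $t$. Gronwall's lemma gives
$$\|h(t)\|_{H^{1/2}}\lesssim\tau^C\|h(\tau)\|_{H^{1/2}}\qquad(T_0\le t\le\tau).\tag{33}$$

**Step 4: higher derivatives.** By (3),
$$\mathcal L_th=(\Lambda-cD)h+V_1h+V_2\bar h+\mathcal Fh.$$
Here $V_1=2|a+W|^2-\gamma$ is real, $V_2=(a+W)^2$, and $\mathcal F$ has finite rank. All space and time derivatives of $V_1,V_2$, and all the norms $\|\mathcal F\|_{L^2\to H^s}$, grow at most polynomially in $t$.

Fix an integer $s\ge1$ and let $f=\partial_y^sh$. Then
$$if_t=(\Lambda-cD)f+V_1f+V_2\bar f+O_{L^2}(t^C\|h\|_{H^{s-1}}).$$
Write $\mathrm{Err}$ for any quantity that is $O(t^C\|h\|_{H^s}\|h\|_{H^{s-1}})$, with $C$ depending on $s$.

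In $\int\bar V_2f_\pm^2$, the frequency of $V_2$ dominates the other two, so these integrals are $\mathrm{Err}$. Thus
$$\frac d{dt}\|f\|_{L^2}^2=-4\operatorname{Im}\int\bar V_2f_+f_-+\mathrm{Err}.$$
Let $\mathcal J=\int\bar V_2f_+|D|^{-1}f_-$, which is itself $\mathrm{Err}$. Differentiate $\mathcal J$ and integrate by parts in the term containing $cDf_+$. Since multiplication by $V_j$ is polynomially bounded on $H^{-1}$,
$$\dot{\mathcal J}=\big(ic-i(2+c)\big)\int\bar V_2f_+f_-+\mathrm{Err}.$$
Therefore $\frac d{dt}\big(\|f\|_{L^2}^2+2\operatorname{Re}\mathcal J\big)=\mathrm{Err}$.

With $m_s=\sup_{[T_0,\tau]}\|h\|_{H^s}$, integration gives
$$m_s^2\lesssim\|h(\tau)\|_{H^s}^2+\tau^{C}m_sm_{s-1}.$$
Estimate (33) controls $m_0$, and induction on $s$ finishes the proof. $\square$

## 6. Proof of the theorem

Let $\dot\xi=c$. We seek a solution of (4) of the form
$$w(t,y)=(W+h)(t,y-\xi(t)).$$
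By (23), we need
$$ih_t=\mathcal L_th+\mathcal Q(h)+R,\qquad\mathcal Q(h)=n(W+h)-n(W)-n'(W)h.$$
We solve the integral equation
$$h(t)=\int_t^\infty\mathcal U(t,\tau)\big[i\mathcal Q(h(\tau))+iR(\tau)\big]\,d\tau.\tag{34}$$

Fix an integer $s\ge1$. The space $H^s$ is an algebra, $\|W\|_{L^2}\to0$, and $\|W\|_{H^s}$ grows polynomially. Hence, for large $t$ and $\|h\|_{H^s},\|h'\|_{H^s}\le A/4$,
$$\|\mathcal Q(h)-\mathcal Q(h')\|_{H^s}\lesssim t^{p_s'}\big(\|h\|_{H^s}+\|h'\|_{H^s}\big)\|h-h'\|_{H^s}$$
for some exponent $p_s'$.

Choose an increasing sequence $L_s>p_s+p_s'+2$. By Proposition 5 and (23), for all sufficiently large $T$ the right side of (34) is a contraction of
$$\Big\{h\in C([T,\infty),\Pi H^s):\ \sup_{t\ge T}t^{L_s}\|h(t)\|_{H^s}\le1\Big\}.$$
This ball is contained in the ball for $s=1$. By uniqueness of the fixed point for $s=1$, all these fixed points agree for large times. We thus obtain a single function $h$ such that, for every $s$, $h(t)\in H^s$ for large $t$ and $\|h(t)\|_{H^s}\to0$.

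Section 2.1 and (1) now produce an $H^1$ solution $u$ of (HW) for large times, with mass $2\ell A^2=M$. For each $s$, it belongs to $H^s$ at some time. By the global well-posedness result quoted in §1, it extends to a solution in $C(\mathbb R,H^s)$ for every $s$. The equation then gives $u\in C^\infty(\mathbb R\times\mathbb T)$.

The function $W$ is bounded in $L^\infty$ by (6), and $\|W\|_{L^2}=O(\kappa^{1/2})$. This proves the last sentence of the theorem.

Finally, let $s>1/2$. As $\kappa\to0$,
$$\|q\|_{\dot H^s}^2=\sigma^2\kappa^2\sum_{k\ge1}k^{2s}(1-\kappa)^{k-1}\sim\sigma^2\,\Gamma(2s+1)\,\kappa^{1-2s},$$
while $\|W-q\|_{H^s}\lesssim\varepsilon\kappa^{1/2-s}$. Under (1), the mode $k$ of $v$ becomes the mode $\ell(2k-1)$ of $u$. Therefore
$$\|u(t)\|_{H^s}\sim(2\ell)^{s+\frac12}\,\sigma\,\Gamma(2s+1)^{\frac12}\,\kappa(2\ell t)^{\frac12-s}.$$
Substituting (22) gives the stated asymptotics. $\blacksquare$
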